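# Stable and generic blow-up in bulk-surface systems with Langmuir type adsorption and Maxwell–Stefan diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider heterogeneous catalysis models which combine Langmuir adsorption with Maxwell–Stefan diffusion on the active surface, as well as Maxwell–Stefan systems in a bulk domain. In every space dimension, we construct an open set of composition-dependent friction coefficients such that, for an open and dense set of initial data, every weak solution becomes discontinuous at a positive time. The result is independent of the chemistry and holds for arbitrarily weak cross-diffusion. The singularity is made stable by additional species which act as a feedback controller.

## 1. Introduction

A solid catalyst offers a finite number of sites to the molecules of a surrounding fluid. The molecules adsorb, move along the surface, react and desorb. Models of this process couple a reaction-diffusion system in the reactor to a second one on its wall. Langmuir's law accounts for the finite capacity of the wall by making adsorption proportional to the fraction of vacant sites.

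Augner and Bothe [2] study such models with Fickian surface diffusion and aim at global existence under a triangular condition on the reactions. They observe that Fick's law does not keep the coverage below the capacity. As a remedy they suggest Maxwell–Stefan or Fick–Onsager diffusion, and they leave its analysis to future work. In the refined model the coverages are automatically bounded. The question is whether they remain regular, at least for typical data and typical material laws.

In the present manuscript we show that they need not. For every dimension we find a number of species and a $C^0$-open set of friction coefficients with the following property (Theorem 8.1 and Corollary 8.2):

*For an $L_1$-open and dense set of initial data, no weak solution is continuous for all positive times.*

The set of coefficients contains polynomials, and the set of data contains smooth, strictly positive functions. Thus the singularities cannot be removed by a small change of the data or of the constitutive law, by a condition on the reactions, or by a selection among weak solutions.

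The result has two limitations. The friction coefficients depend on the composition, and the number of species is large and not explicit. We make no claim for constant friction coefficients.

## 2. A brief literature overview

For Fickian bulk-surface systems, global existence under intermediate sum conditions is studied in [2, 17, 23]. A thermodynamic framework for heterogeneous catalysis is developed in [20].

Local strong solutions of the Maxwell–Stefan equations are constructed in [5, 11] and global weak solutions in [13]. Weak-strong uniqueness is proved in [12]. Recently, Bothe [6] obtained global strong solutions for the ternary system, for additive friction coefficients and for an affine Darken class. For general quasilinear systems there are continuation criteria [1] and partial regularity theorems [7, 10].

On the negative side, Stará and John [21] constructed parabolic systems which lose continuity in dimensions $n\ge3$. Mooney [15, 16] treated $n=2$, including quasilinear systems. Auscher, Egert and Kosmala [3] recently found unbounded solutions of linear equations with complex coefficients for $n=1$. These works are the closest to ours. They exhibit particular solutions of particular systems, and the systems are not of Maxwell–Stefan form. To our knowledge, no such singularity has been shown to persist under arbitrary small perturbations of the data and the coefficients.

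We borrow several ideas.

- Spiralling self-similar solutions appear in [9, 16].
- Defining the nonlinearity along a previously constructed solution is the method of [15, 21, 22].
- Deducing stable blow-up from linear stability modulo symmetries is a familiar scheme, cf. [4].
- Finite-dimensional output feedback comes from control theory, cf. [19].
- Independence of higher derivatives is used as in Nash's free maps [18].

The new step is to build the controller into the diffusion matrix. As a result, we never need to compute the spectrum of the linearisation.

The manuscript is organised as follows. Section 3 fixes the model and Section 4 provides the linear estimates. We construct a self-similar solution in Section 5 and stabilise it in Section 6. Section 7 treats the nonlinear problem, and Section 8 contains the main result.

## 3. Modelling assumptions

Let $\Sigma$ be a smooth Riemannian manifold of dimension $n\ge1$ and finite volume, for example the wall of a reactor or a bounded domain in $\mathbb R^n$. The composition $c$ of an ideal mixture of $N$ species lies in $\mathbb D=\{c\in[0,1]^N:\sum_ic_i=1\}$ and obeys
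$$
\partial_tc_i+\operatorname{div}J_i=r_i,\qquad-\nabla c_i=\sum_{j\ne i}f_{ij}(c)\,(c_jJ_i-c_iJ_j),\qquad\sum_iJ_i=0.\tag{3.1}
$$
The friction coefficients $f_{ij}=f_{ji}$, $i\neq j$, are continuous and strictly positive on $\mathbb D$. Of the sources we only require
$$
|r|\le C_r(1+|\nabla c|).\tag{3.2}
$$
This covers reactions, sorption and advection by a bounded velocity.

**Definition 3.1.** A *weak solution* on $[0,T_0]$ is a $\mathbb D$-valued function $c\in C([0,T_0];L_{2,\rm loc})\cap L_2(0,T_0;H^1_{\rm loc})$ which satisfies (3.1) in distributions for some $J\in L_{2,\rm loc}$. No boundary condition is imposed. A point $(T,x_*)$ with $T>0$ is *singular* if there are $t_k\uparrow T$ and $\ell_k\to0$ such that
$$
\liminf_{k\to\infty}\ \inf_{a\in\mathbb R^N}\ \ell_k^{-n}\int_{B_{\ell_k}(x_*)}|c(t_k,x)-a|^2\,dx>0 .
$$

No representative of $c$ is continuous at a singular point.

In the catalysis model, $\Sigma=\partial\Omega$ for a bounded smooth domain $\Omega\subset\mathbb R^{n+1}$, and $c_N$ is the fraction of vacant sites. For $i<N$, the bulk concentrations solve
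$$
\partial_tc_i^\Omega+\mathbf u\cdot\nabla c_i^\Omega-d_i\Delta c_i^\Omega=r_i^\Omega(c^\Omega),\qquad-d_i\partial_\nu c_i^\Omega=s_i:=k_i^{\rm ad}c_i^\Omega c_N-k_i^{\rm de}c_i .\tag{3.3}
$$
They are coupled to (3.1) through $r_i=r_i^\Sigma(c)+s_i$ for $i<N$ and $r_N=-\sum_{i<N}r_i$. The constants $d_i,k_i^{\rm ad},k_i^{\rm de}$ are positive, $\mathbf u$ is bounded, and $r^\Omega,r^\Sigma$ are continuous. For a weak solution of the coupled system, $c^\Omega$ is required to be a bounded, non-negative energy solution of (3.3).

## 4. On the $L_2$-theory for the linearised problem

Until Section 8 we work with systems
$$
\partial_tv=\operatorname{div}(A(v)\nabla v)\quad\text{in }(-\infty,0)\times\mathbb R^n,\tag{4.1}
$$
where the matrix $A$ acts on the components of $v$. In the similarity variables $\tau=-\log(-t)$ and $y=x/\sqrt{-t}$, the left-hand side becomes $\partial_\tau v+\frac y2\cdot\nabla v$. We write $\rho=|y|$, $\hat y=y/\rho$ and $\langle y\rangle=(1+\rho^2)^{1/2}$.

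**Definition 4.1.** A *self-similar pair* $(A,v_*)$ consists of a smooth solution $v_*$ of (4.1) and a matrix function $A$ with the following properties.

1. $A$ is smooth, symmetric and positive definite near the closure of the range of $v_*$.
2. $v_*$ is $P$-periodic in $\tau$, with $\theta:=e^{-P/8}\le\frac1{10}$.
3. $|\partial_\tau^k\nabla_y^lv_*|\le C_{kl}\langle y\rangle^{-l}$ for all $k,l$.

Let $\varpi=\langle y\rangle^{-n-1}$ and $X=L_2(\mathbb R^n,\varpi\,dy)$, with norm $\|\cdot\|$. We consider
$$
\partial_\tau\phi+\tfrac y2\cdot\nabla\phi=\operatorname{div}(\tilde A\nabla\phi+\tilde K\phi+F_1)+F_0\quad\text{for }0<\tau<P+1.\tag{4.2}
$$
The linearisation at $v_*$ is the case $\tilde A=A(v_*)$, $\tilde K\phi=DA(v_*)[\phi]\nabla v_*$ and $F_0=F_1=0$. We denote its period map $\phi(0)\mapsto\phi(P)$ by $\mathcal M$.

Equation (4.1) is invariant under translations, rotations and parabolic dilations. Differentiating $v_*$ along these groups gives solutions of the linearisation, the *symmetry modes*. Their values at $\tau=0$, and also at $\tau=P$, form the space
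$$
\mathcal G=\big\{\sigma_0\,\partial_tv_*+(b+\sigma_1x+\mathsf Zx)\cdot\nabla v_*\ \text{ at }t=-1\ :\ \sigma_0,\sigma_1\in\mathbb R,\ b\in\mathbb R^n,\ \mathsf Z=-\mathsf Z^{\mathsf T}\big\}.
$$
Let $\Pi$ be the orthogonal projection of $X$ onto $\mathcal G^\perp$.

**Lemma 4.2 (Energy estimate).** *Let $\tilde A$ be bounded, measurable and uniformly elliptic, let $|\tilde K|\le C\langle y\rangle^{-1}$, and let $F_0,F_1\in L_2(0,P+1;X)$. Then (4.2) is well-posed in $X$, and*
$$
\tfrac{d}{d\tau}\|\phi\|^2+\tfrac14\|\phi\|^2+C^{-1}\|\nabla\phi\|^2\le C\big(\|\langle y\rangle^{-1}\phi\|^2+\|F_0\|^2+\|F_1\|^2\big).\tag{4.3}
$$
*Let $\phi_j$ be solutions with bounded initial values, uniform bounds on the coefficients, and sources tending to zero. Then $(\langle y\rangle^{-1}\phi_j)$ is precompact in $L_2(0,P+1;X)$. If, in addition, $\phi_j\rightharpoonup0$ in that space and $\tau_j\to P$, then*
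$$
\limsup_j\|\phi_j(\tau_j)\|\le\theta\limsup_j\|\phi_j(0)\|.\tag{4.4}
$$

*Proof.* In the variables $(t,x)$ the drift disappears, so Lions' theorem gives well-posedness and the energy identity. Test with $\varpi\phi$ and use
$$
\operatorname{div}(y\varpi)=\big(-1+(n+1)\langle y\rangle^{-2}\big)\varpi,\qquad|\nabla\varpi|\le C\langle y\rangle^{-1}\varpi .
$$
Young's inequality then yields (4.3). By Gronwall's lemma and the Aubin–Lions lemma, $(\phi_j)$ is bounded in $L_\infty(X)$ and precompact in $L_{2,\rm loc}$. The factor $\langle y\rangle^{-1}$ makes the tails uniformly small. Integrating (4.3) gives (4.4). ∎

We also need the following classical argument of Holmgren type.

**Lemma 4.3 (Sideways uniqueness).** *Let $\mathcal D$ be a second order ordinary differential operator in $\rho$ on an interval, with smooth matrix coefficients and invertible leading coefficient. Let $Y(\tau,\rho)$ be a smooth solution of $\partial_\tau Y=\mathcal DY$ for $\tau$ in an open interval $I$. If $Y$ vanishes for $\rho$ near some $\rho_0$, then $Y=0$.*

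*Proof.* Let $\eta\in C_c^\infty(I)$ be of Gevrey order $3/2$, and put $Y_k=\int Y\,(-\partial_\tau)^k\eta\,d\tau$. Then $\mathcal DY_k=Y_{k+1}$, with zero Cauchy data at $\rho_0$. On compact intervals, the Cauchy kernel of $\mathcal D$ is bounded by $C|\rho-\rho'|$. Iterating $k$ times gives
$$
|Y_0|\le\frac{C^k}{(2k)!}\sup|Y_k|\le\frac{C^{k+1}(k!)^{3/2}}{(2k)!}\to0 .
$$
Such functions $\eta$ approximate every Dirac mass in $I$, so $Y=0$. ∎

## 5. Construction of a self-similar solution

We start with a scalar complex equation. Throughout, $\mu=i\omega$ with $\omega>0$, and $P=2\pi/\omega$. We write $U$ for Tricomi's function and ${}_1F_1$ for Kummer's function, see [8].

**Lemma 5.1.** *Let $\vartheta\in(0,\pi/2)$ and let $\omega$ be small enough. There are $R_0>0$ and nowhere vanishing smooth functions $a,W$ of $\rho^2\in[0,\infty)$ such that*
$$
\rho^{1-n}(\rho^{n-1}aW')'=\mu W+\tfrac\rho2W',\qquad|\arg a|<\vartheta,\qquad\frac{d|W|}{d(\rho^2)}<0.\tag{5.1}
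$$
*Moreover, $a$ is constant near $0$. For $\rho\ge R_0$ we have $a=1$ and $W=W_o:=4^{-\mu}U(\mu,\frac n2,\frac{\rho^2}4)\sim\rho^{-2\mu}$.*

*Proof.* Given a curve $\xi(\rho)$ in $\mathbb C\setminus\{0,\frac12\}$, define $q$, $a$ and $W$ by
$$
q=\frac{\rho\xi'+n\xi-\mu}{\xi(\frac12-\xi)},\qquad a=\frac{\rho^2}q,\qquad\frac{W'}W=\frac{q\xi}\rho .
$$
Then $aW'=\rho\xi W$, and the differential equation in (5.1) holds. Conversely, a solution satisfies these relations with $\xi=aW'/(\rho W)$. We therefore look for a curve with
$$
|\arg q|<\vartheta,\qquad\operatorname{Re}(q\xi)<0.\tag{5.2}
$$

*Outer piece.* The function $W_o$ solves the equation with $a=1$. The quantity $\rho^{n-1}e^{-\rho^2/4}\operatorname{Re}(\overline W_oW_o')$ has derivative $\rho^{n-1}e^{-\rho^2/4}|W_o'|^2$ and vanishes at infinity. It is thus negative, so the corresponding curve $\xi_o$ satisfies (5.2). As $s\to0$, the derivative $\partial_sU(\mu,\frac n2,s)$ is asymptotic to a non-zero multiple of $s^{-n/2}$. Hence $\xi_o=\partial_sU/(2U)\to\infty$ as $\rho\to0$.

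*Inner piece.* Take $a=Le^{-i\vartheta/2}$ and $W={}_1F_1(\mu,\frac n2,\frac{\rho^2}{4a})$. As $L\to\infty$, the corresponding curve $\xi_i$ tends to $\mu/n$ uniformly on bounded intervals. For large $L$ we therefore have $\operatorname{Re}(\xi_i/a)<0$ there, including at $\rho=0$.

*Connection.* Put $\zeta=\xi/(\frac12-\xi)$ and $Z=\log\zeta$. The half-plane $\operatorname{Re}\xi<0$ corresponds to the disc $|\zeta+\frac12|<\frac12$, and $\xi=\infty$ corresponds to $\zeta=-1$. Furthermore,
$$
q=2\rho Z'+\frac{n\xi-\mu}{\xi(\frac12-\xi)} .
$$
Call a segment in the $Z$-plane *good* if (5.2) holds along it with its direction in place of $q$. A good segment satisfies (5.2) when it is traversed fast enough near a fixed $\rho>0$.

The value $\xi=\mu/n$ corresponds to $\zeta_*=\mu/(\frac n2-\mu)$. This point lies on the boundary of the disc, with $\arg\zeta_*\in(\frac\pi2,\pi)$ and $|\zeta_*|\le2\omega$. Consider the segment from $\log\zeta_*$ to $\log\frac12+i\pi$. For small $\omega$, its direction has argument in $(0,\vartheta)$. It stays in the closed disc $|\zeta|\le-\cos\arg\zeta$, because $\log(-\cos)$ is concave on $(\frac\pi2,\pi]$. Thus $\arg\xi\in[\frac\pi2,\pi]$ along it, and it is good. Segments with nearby end points are good as well.

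Fix $\rho_*$ so small that $\zeta_o(\rho_*)$ is close to $-1$. Then fix $L$ so large that $\zeta_i$ is close to $\zeta_*$ on $[0,\rho_*]$. On a short interval $[\rho_*-\varsigma,\rho_*]$, run along two segments: from $\zeta_i(\rho_*-\varsigma)$ to $\frac12\zeta_o(\rho_*)$, and from there to $\zeta_o(\rho_*)$. The second segment has positive real direction and lies in the open disc, so it is good too.

This gives a continuous, piecewise smooth curve satisfying (5.2). The conditions (5.2) are open and convex in $Z'$, so they survive a local mollification of the three corners. Normalising $W$ finishes the proof. ∎

The value $w=e^{\mu\tau}W(\rho)$ determines $\rho^2$ and $\tau\bmod P$ smoothly. Consequently, a smooth function of $(\tau\bmod P,\rho^2)$ which is constant for large $\rho$ can be written as a smooth function of $w$ near the annulus $1\le|w|\le|W(0)|$. We apply this to $\alpha=|a|$ and to the real symmetric $2\times2$ matrix
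$$
A_0=\alpha\big(\cos\beta\;I+\sin\beta\,(e\otimes ie+ie\otimes e)\big),\qquad\beta=\arg a,\quad e=e^{\mu\tau}W'/|W'| .
$$
We choose the extensions equivariant under rotations of $w$. Since $A_0e=ae$, the function $w_*=e^{\mu\tau}W$ solves (4.1) with the matrix $A_0$.

We also put $\mathsf n=e^{\mu\tau}W'/|W'|^2$. Then $\mathsf n\cdot\nabla w_*=\hat y$, where the dot is the real scalar product of state vectors, and $\rho\,\mathsf n$ is smooth in $(\tau,\rho^2)$. When further components are present, $\mathsf n$ is extended by zero.

Next we add components which record the position. Let $\mathcal A=\{R_0<|y|<R_0+2\}$, and write $|Y|_1=\sum_{k,l}|Y_{kl}|$ for a matrix $Y$.

**Lemma 5.2.** *Let $\delta>0$. For suitable $\vartheta$ and $\omega$, there is a self-similar pair $(A_1,v_*)$ with $v_*=e^{\mu\tau}V(y)$ and $V=(W,\dots)\in\mathbb C^p$ such that:*

1. *$V(\mathsf Oy)=\varrho(\mathsf O)V(y)$ for a unitary representation $\varrho$ of $O(n)$. The matrix $A_1$ is equivariant under $\varrho$ and under multiplication by unit complex numbers.*
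2. *$v_*$ is an embedding of $(\mathbb R/P\mathbb Z)\times(\mathbb R^n\setminus\{0\})$.*
3. *$A_1=I$ near $v_*(\mathbb R\times\mathcal A)$. For $y$ in some ball $B\subset\mathcal A$, the vectors $\partial_y^\gamma v_*$ with $1\le|\gamma|\le3$ are linearly independent over $\mathbb R$.*
4. *$|A_1/\alpha-I|_1\le\delta$ on the range of $v_*$.*

We shall use property 2 as follows. Let a smooth field be given on $(\mathbb R/P\mathbb Z)\times(\mathbb R^n\setminus\{0\})$, with compact support. It extends to a smooth function of the state $v$: compose it with the nearest point projection onto the embedded manifold, and multiply by a cut-off of the distance. Since $|W|$ is strictly monotone, the rest of the range does not interfere. The extension preserves bounds, symmetry and equivariance. We write $v^\perp$ for $v$ minus its projection, and $\phi^\perp$ for the normal part of a vector $\phi$ at $v_*$.

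*Proof.* Let $Y_l(\hat y)$ be the vector formed by a real orthonormal basis of the spherical harmonics of degree $l$. Its length is constant. Put
$$
\mathcal D_lh=\rho^{1-n}(\rho^{n-1}\alpha h')'-\alpha\,l(l+n-2)\rho^{-2}h-\tfrac\rho2h'-\mu h .
$$
A *marker* is a smooth function $h(\rho)Y_l(\hat y)$ such that $\mathcal D_lh=-\rho^{1-n}(\rho^{n-1}g)'$ for some $g\in C_c^\infty(0,\infty)$ which vanishes on $[R_0,R_0+2]$.

Suppose that $\mathcal D_lh$ vanishes near $0$, near $\infty$ and on $[R_0,R_0+2]$. Then $g$ exists provided that $\int\rho^{n-1}\mathcal D_lh\,d\rho$ vanishes over each of $(0,R_0)$ and $(R_0+2,\infty)$. For a bump function $h\ge0$, this integral has imaginary part $-\omega\int\rho^{n-1}h\,d\rho\ne0$. Hence both conditions can be met by adding multiples of bumps with prescribed supports.

*Markers for the direction.* Take $l=1$ and $h=\rho\,U(\mu+\frac12,\frac n2+1,\frac{\rho^2}4)$ for $\rho\ge R_0$. This solves $\mathcal D_1h=0$ and is asymptotic to a multiple of $\rho^{-2\mu}$. It has no zeros, by the argument used for $W_o$. Continue it without zeros to $(0,R_0)$, so that it equals the regular solution near $0$. Correcting it by two bumps with disjoint supports gives two markers without common zeros in $\rho>0$. Together with $w_*$ they determine $(\tau\bmod P,y)$ smoothly. This gives property 2.

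*Markers for independence.* Fix $y_0\in\mathcal A$. Every solution of $\mathcal D_lh=0$ on $[R_0,R_0+2]$ extends to a compactly supported marker. Let $L_1+L_2+L_3$ be a real constant coefficient operator, with $L_k$ homogeneous of order $k$, which annihilates all these markers at $y_0$. By expansion in spherical harmonics, it annihilates at $y_0$ every solution of $\Delta S=\mu S+\frac y2\cdot\nabla S$ on $\mathcal A$.

Take $S=F(e\cdot y)$, where $|e|=1$ and $F''=\mu F+\frac s2F'$. The values of $F$ and $F'$ at $s=e\cdot y_0$ are arbitrary, so
$$
L_2(e)+\tfrac s2L_3(e)=0,\qquad L_1(e)+\tfrac s2L_2(e)+\big(\mu+\tfrac12+\tfrac{s^2}4\big)L_3(e)=0 .
$$
Taking imaginary parts gives $L_3=0$, and then $L_2=L_1=0$. Therefore finitely many markers already give the independence in property 3 at $y_0$, and hence on a ball $B$.

*The matrix.* Collect the chosen markers in a vector $S=(hY_l)$, and let $V=(W,\varsigma S)$ with $\varsigma>0$. Put $\mathsf g=e^{\mu\tau}(0,\varsigma gY_l)$ and
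$$
D=\mathsf g\otimes\mathsf n+\mathsf n\otimes\mathsf g-(\mathsf g\cdot\partial_\rho v_*)\,\mathsf n\otimes\mathsf n .
$$
Both $\mathsf n$ and $\mathsf g$ are orthogonal to the angular derivatives of $v_*$, because $|Y_l|$ is constant. Thus $D\nabla v_*=\mathsf g\otimes\hat y$. Extend $D$ to a function of $v$, and set $A_1=\operatorname{diag}(A_0,\alpha I)+D$. By the definition of a marker, $v_*$ solves (4.1). Properties 1 and 3 hold by construction. For property 4, first choose $\vartheta$ small and then $\varsigma$. ∎

## 6. Stabilisation by additional species

We first show that the linearisation at $(A_1,v_*)$ can be observed and controlled from a small set. Let $\mathcal M_1$ be its period map.

**Lemma 6.1 (Observability and controllability).** *Let $Q=I\times B'$, where $I\subset(0,P)$ is an open interval and $B'\subset B$ is a ball.*

1. *If a solution of the linearisation in $X$ satisfies $\phi^\perp=0$ in $Q$, then $\phi(P)\in\mathcal G$.*
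2. *Let $\sup I=P$. For a symmetric matrix field $\mathsf S$ on $Q$, let $\mathcal C\mathsf S$ be the value at $\tau=P$ of the solution with zero initial value and $F_1=\mathsf S\nabla v_*$. Then $\{\mathcal C\mathsf S:\mathsf S\in C_c^\infty(Q)\}$ is dense in $X$.*

*Proof. Unique continuation.* We claim that a smooth solution of the linearisation, or of its adjoint, which vanishes in $Q$ vanishes in $I\times\mathbb R^n$. By equivariance, the equation for $e^{-\mu\tau}\phi$ has $\tau$-independent coefficients. For $n=1$, Lemma 4.3 applies directly.

Let $n\ge2$. In $\mathcal A$ the equation is the heat equation, or its adjoint, written in similarity variables. By spatial analyticity, $\phi$ vanishes in $I\times\mathcal A$. Decompose $L_2(S^{n-1};\mathbb C^p)$ into the isotypic components of the action of $O(n)$, which are finite-dimensional. On each component the equation is a system in $(\tau,\rho)$ with positive definite leading coefficient. Lemma 4.3 proves the claim.

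*Proof of 1.* We use the variables $(t,x)$ and write $\Box=\partial_t-\Delta$. In $Q$ we have $\phi=\Xi^0\partial_tv_*+\sum_k\Xi^k\partial_kv_*$ with smooth coefficients, and $\Box v_*=\Box\phi=0$. Therefore
$$
0=\sum_k(\Box\Xi^k)\,\partial_kv_*+(\Box\Xi^0)\,\Delta v_*-2\sum_{k,l}\partial_l\Xi^k\,\partial_k\partial_lv_*-2\sum_l\partial_l\Xi^0\,\partial_l\Delta v_* .
$$
By the independence of the derivatives of $v_*$,
$$
\nabla\Xi^0=0,\qquad\partial_l\Xi^k+\partial_k\Xi^l=\partial_t\Xi^0\,\delta_{kl},\qquad\Box\Xi^k=0 .
$$
The first two relations show that $(\Xi^k)_k=b(t)+\mathsf Z(t)x+\frac12\partial_t\Xi^0\,x$ with $\mathsf Z$ skew. The third shows that $b$, $\mathsf Z$ and $\partial_t\Xi^0$ are constant. So $\phi$ equals a symmetry mode in $Q$. The same then holds in $I\times\mathbb R^n$, and hence at all later times.

*Proof of 2.* Let $\psi_P\in L_2(\varpi^{-1}dy)$ annihilate all $\mathcal C\mathsf S$, and let $\psi$ solve the adjoint equation with final value $\psi_P$. Then the symmetric part of $\sum_k\partial_k\psi\otimes\partial_kv_*$ vanishes in $Q$. This means that
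$$
\partial_k\psi=\sum_l\mathsf Z_{kl}\,\partial_lv_*
$$
for a smooth skew matrix field $\mathsf Z$. For $j\ne k$, the coefficient of $\partial_j^2v_*$ in the identity $\partial_j\partial_k\psi-\partial_k\partial_j\psi=0$ is $\mathsf Z_{kj}$. Hence $\mathsf Z=0$, and $\nabla\psi=0$ in $Q$.

The adjoint equation now gives $\psi=e^{-n\tau/2}\psi_0$ in $Q$, with a constant vector $\psi_0$. This function solves the adjoint equation on all of $\mathbb R^n$, so it equals $\psi$ in $I\times\mathbb R^n$. It belongs to $L_2(\varpi^{-1}dy)$ only if $\psi_0=0$. Thus $\psi_P=0$. ∎

The next result is the core of the paper.

**Proposition 6.2 (A linearly stable pair).** *Let $n\ge1$ and $\delta\in(0,1)$. There is a self-similar pair $(A,v_*)$ with $m$ real components, where $m+1$ is a power of two, such that:*

1. *$A$ is smooth, symmetric and positive definite on $\mathbb R^m$, and $A=I$ outside a compact set.*
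2. *$A^{-1}=\varphi\,(I+Y)$ with a smooth scalar $\varphi>0$ and $|Y|_1\le\delta$. Outside a compact set, $\varphi=1$ and $Y=0$.*
3. *$v_*$ is not constant on $B_1(0)$ at $t=-1$, and $\|\Pi\mathcal M\|\le2\theta$.*

*Proof.* Take $(A_1,v_*)$ from Lemma 5.2, with $\delta/4$ in place of $\delta$. We add real components $z_j$, with unit vectors $e_j$, which vanish on the self-similar solution. They record a measurement of $\phi^\perp$, act on $\phi$ later in the period, and are then erased.

*Step 1: the extended system.* Put
$$
A=\operatorname{diag}(A_1,\alpha I)+\sum_j\Big[z_j\mathsf S_j+\big(G_j\cdot v^\perp-b\rho\,z_j\big)\big(e_j\otimes\mathsf n+\mathsf n\otimes e_j\big)\Big].
$$
Here $b(\tau,\rho^2)$ is smooth, compactly supported and regarded as a function of $w$. The vector fields $G_j$ and the symmetric matrix fields $\mathsf S_j$ have compact support in $(0,P)\times B$, and are extended as described after Lemma 5.2. The sum vanishes on $(v_*,0)$, so $(v_*,0)$ is a solution.

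The linearisation consists of two parts. The function $\phi$ solves the linearisation at $(A_1,v_*)$ with the source $F_1=\sum_jz_j\mathsf S_j\nabla v_*$, and
$$
\partial_\tau z_j+\tfrac y2\cdot\nabla z_j=\operatorname{div}\big(\alpha\nabla z_j-b\,y\,z_j+(G_j\cdot\phi^\perp)\,\hat y\big).\tag{6.1}
$$
The space of symmetry modes is $\mathcal G\times\{0\}$.

Let $\mathcal K(\tau,y;\tau',y')$ be the fundamental solution of (6.1) with $b=0$ and $G_j=0$, and let $k=-\partial_{\rho'}\mathcal K$. For $y_0\in B$, the function $\mathcal K(P,y_0;\tau',\cdot)$ tends to the Dirac mass at $y_0$ as $\tau'\uparrow P$. So $k(P,y_0;\cdot)$ does not vanish identically on $(1,P)\times B$. By continuity, there are cylinders
$$
Q_1=(\tau_1,\tau_1')\times B',\qquad Q_2=(\tau_2,P)\times B'',\qquad1<\tau_1<\tau_1'<\tau_2<P,
$$
with $B',B''\subset B$, such that $k\ne0$ on $\overline{Q_2}\times\overline{Q_1}$. We shall take $G_j$ supported in $Q_1$, $\mathsf S_j$ supported in $Q_2$, and $b$ supported in $0\le\tau\le1$. Put $\varsigma=\theta/10$.

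*Step 2: an ideal feedback.* For the linearisation at $(A_1,v_*)$, define the bounded operator $\mathcal O:X\to L_2(Q_1)$ by $\mathcal O\phi(0)=\phi^\perp|_{Q_1}$. Let $\mathcal P$ be the orthogonal projection onto $(\ker\mathcal O)^\perp$. By Lemma 6.1(1), $\Pi\mathcal M_1=\Pi\mathcal M_1\mathcal P$.

Choose orthogonal projections $\mathcal P_\nu\uparrow\mathcal P$ of finite rank, with ranges in $\mathcal O^*C_c^\infty(Q_1)$. For any unit vectors $\phi_\nu$, the sequence $(\mathcal P-\mathcal P_\nu)\phi_\nu$ tends weakly to zero. By (4.4), it follows that $\|\Pi\mathcal M_1(\mathcal P-\mathcal P_\nu)\|\le\theta+\varsigma$ for large $\nu$.

The operator $\Pi\mathcal M_1\mathcal P_\nu$ has the form $\sum_i\langle g_i,\mathcal O\,\cdot\,\rangle\psi_i$, with finitely many $g_i\in C_c^\infty(Q_1)$. By Lemma 6.1(2), we can approximate each $-\psi_i$ by some $\mathcal C\mathsf T_i$ with $\mathsf T_i\in C_c^\infty(Q_2)$. We obtain
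$$
\Big\|\Pi\Big(\mathcal M_1+\sum_i\langle g_i,\mathcal O\,\cdot\,\rangle\,\mathcal C\mathsf T_i\Big)\Big\|\le\theta+2\varsigma.\tag{6.2}
$$

*Step 3: realisation of the feedback.* Consider initial values $(\phi_0,0)$. The solution $z$ vanishes up to time $\tau_1$, so $b$ plays no role. The function $\phi$ is not affected by $z$ before $\tau_2$. Hence, for $\zeta\in Q_2$,
$$
\sum_jz_j\mathsf S_j(\zeta)=\int_{Q_1}k(\zeta;\zeta')\sum_j\mathsf S_j(\zeta)\;G_j(\zeta')\cdot(\mathcal O\phi_0)(\zeta')\,d\zeta' .
$$
Choose finitely many $\mathsf S_j$ and $G_j$ such that $\sum_j\mathsf S_j\otimes G_j$ approximates $k^{-1}\sum_i\mathsf T_i\otimes g_i$ in $L_2(Q_2\times Q_1)$. The operator $\mathcal C$ is bounded on $L_2(Q_2)$. By (6.2), we can thus achieve $\|\Pi\phi(P)\|\le(\theta+3\varsigma)\|\phi_0\|$.

Now multiply all $G_j$ by a small number and divide all $\mathsf S_j$ by it. This leaves $\phi$ unchanged and gives $\|z(P)\|\le\varsigma\|\phi_0\|$. Finally, add components with $G_j=0$ and $\mathsf S_j=0$ until $m+1$ is a power of two.

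*Step 4: erasure.* Consider initial values $(0,z_0)$. Then $\phi=0$ before $\tau_2$, so $z$ solves (6.1) without the last term. Take
$$
b=\Lambda\,\gamma(\tau)\,\eta\big(\Lambda^{-2}\log\langle y\rangle\big),\qquad\Lambda\ge1 .
$$
Here $\gamma$ is smooth, positive on $(0,1)$ and zero elsewhere in the period. The cut-off $0\le\eta\le1$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Then $\operatorname{div}(by)\ge\Lambda\gamma\eta-C/\Lambda$.

Put $I_0=\|z\|^2$ and $I_1=\|\langle y\rangle^{-1}z\|^2$. Both weights decrease along the drift $by$, and $\eta\neq1$ only where $\langle y\rangle\ge e^{\Lambda^2}$. The computation behind (4.3) therefore gives
$$
I_0'\le\big(-\tfrac14+C/\Lambda\big)I_0+CI_1,\qquad I_1'\le(C-\Lambda\gamma)I_1+C\Lambda e^{-2\Lambda^2}I_0,
$$
with $C$ independent of $\Lambda$. As $\Lambda\to\infty$, it follows that
$$
\int_0^PI_1\,d\tau=o(1)\|z_0\|^2,\qquad I_0(P)\le(\theta^2+o(1))\|z_0\|^2 ,
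$$
uniformly in $z_0$. The first estimate makes the source for $\phi$ arbitrarily small. So, for large $\Lambda$, we have $\|(\phi,z)(P)\|\le(\theta+\varsigma)\|z_0\|$.

Steps 3 and 4 give $\|\Pi\mathcal M\|\le\sqrt2\,(\theta+4\varsigma)\le2\theta$.

*Step 5: extension.* On the closure of the range we have $|A/\alpha-I|_1\le\delta/4$. The norm $|\cdot|_1$ is submultiplicative. Hence $A^{-1}=\varphi(I+Y)$ with $\varphi=1/\alpha$ and $|Y|_1\le\delta$ on a neighbourhood of this compact set. Multiply $\log\varphi$ and $Y$ by a cut-off which is supported in that neighbourhood and equals $1$ on a smaller one. This changes neither the solution nor its linearisation. ∎

## 7. Nonlinear stability

Fix the pair $(A,v_*)$ from Proposition 6.2, and put $\lambda=e^{-P/2}$. Constants in this section depend only on this pair. We allow perturbed equations
$$
\partial_tv=\operatorname{div}\big((A(v)+\mathsf E(t,x))\nabla v\big)+r,\tag{7.1}
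$$
where $\mathsf E$ is a measurable field of linear maps on $\mathbb R^{m\times n}$.

**Definition 7.1.** Let $\varepsilon>0$, $L\ge1$ and $R\ge L^2\varepsilon^{-4}$. A weak solution $v\in C(L_2)\cap L_2(H^1)$ of (7.1) on $[s,1]\times B_R$ is *admissible with initial time $s$* if
$$
|s+1|\le\varepsilon^{1/2},\qquad|v|\le L,\qquad|\mathsf E|\le\varepsilon^2,\qquad|r|\le R^{-1}(1+|\nabla v|),
$$
and
$$
\int_{B_R}|v(s,x)-v_*(s,x)|^2\,\varpi(x)\,dx\le\varepsilon^2 .
$$

Admissibility reproduces itself on a smaller scale.

**Lemma 7.2.** *Let $\varepsilon$ be small enough, and let $v$ be admissible. There are $s'=-1+O(\varepsilon)$, $\ell=\lambda(1+O(\varepsilon))$, $x'=O(\varepsilon)$ and $\mathsf O\in SO(n)$ such that*
$$
v'(t,x)=v\big(-\lambda^2+\ell^2(t-s'),\;x'+\ell\,\mathsf Ox\big)
$$
*is admissible with initial time $s'$ and the same $\varepsilon,L,R$.*

*Proof. Step 1: localisation.* We use similarity variables, starting at $\tau_0=-\log(-s)$. Let $\eta(y)$ be a standard cut-off which equals $1$ on $B_{R/4}$ and is supported in $B_{R/2}$. The function $\phi=\eta\,(v-v_*)$ solves (4.2) on $[\tau_0,\tau_0+P+1]$ with
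$$
\tilde A=A(v)+\mathsf E,\qquad\tilde K=\int_0^1DA\big(v_*+\sigma(v-v_*)\big)[\,\cdot\,]\,d\sigma\;\nabla v_* .
$$
Outside $B_{R/2}$ we may take the coefficients of the linearisation.

The sources $F_0,F_1$ consist of $\eta\,\mathsf E\nabla v_*$, the rescaled term $\eta r$, and terms containing $\nabla\eta$. Caccioppoli's inequality bounds $\iint|\nabla v|^2$ by $CL^2$ on every unit ball that occurs. Also, $\int_{|y|\ge R/4}\varpi\le C/R$. Therefore
$$
\int_{\tau_0}^{\tau_0+P+1}\big(\|F_0\|^2+\|F_1\|^2\big)\,d\tau\le C(\varepsilon^4+L^2/R)\le C\varepsilon^4 .
$$

*Step 2: contraction.* We claim that, for small $\varepsilon$, there is $\Gamma\in\mathcal G$ with
$$
\|\Gamma\|\le\varepsilon\|\mathcal M\|,\qquad\|\phi(P)-\Gamma\|\le\varepsilon/2.\tag{7.2}
$$
Suppose that this fails along a sequence $\varepsilon_j\to0$, and consider the normalised functions $\phi_j(\tau)=\varepsilon_j^{-1}\phi(\tau_{0,j}+\tau)$. We have $\tau_{0,j}\to0$ and $\|\phi_j(0)\|\le1+o(1)$, and the sources tend to zero.

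By (4.3), $\phi_j$ and $\nabla\phi_j$ are bounded in $L_2(X)$. In particular, $v_j-v_*\to0$ in $L_{2,\rm loc}$. Along a subsequence, $\tilde A_j$ and $\tilde K_j$ therefore converge almost everywhere and boundedly to the coefficients $A_*$ and $K_*$ of the linearisation. Hence $\phi_j$ converges weakly to a solution $\psi$ of the linearisation with $\|\psi(0)\|\le1$.

The difference $\phi_j-\psi$ solves (4.2) with the coefficients $\tilde A_j,\tilde K_j$ and the additional source
$$
F_1=(\tilde A_j-A_*)\nabla\psi+(\tilde K_j-K_*)\psi .
$$
This tends to zero in $L_2(X)$ by dominated convergence. By (4.4) and the continuity of $\psi$,
$$
\limsup_j\|\phi_j(P-\tau_{0,j})-\psi(P)\|\le2\theta .
$$
Moreover, $\|\Pi\psi(P)\|\le2\theta$ by Proposition 6.2. Since $4\theta<\frac12$, the choice $\Gamma=\varepsilon_j(1-\Pi)\psi(P)$ satisfies (7.2) for large $j$. This is a contradiction.

*Step 3: change of frame.* Represent $\Gamma$ by parameters $\sigma_0,\sigma_1,b,\mathsf Z$ of size $O(\varepsilon)$, as in the definition of $\mathcal G$. Put $s'=-1+\sigma_0$ and $\Psi y=b+e^{\sigma_1I+\mathsf Z}y$. In the variables $(t,x)$, Taylor's formula and Definition 4.1 give
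$$
|v_*(s',\Psi y)-v_*(-1,y)-\Gamma(y)|\le C\varepsilon^2\quad\text{for all }y .
$$
Periodicity gives $v_*(-\lambda^2,\lambda y)=v_*(-1,y)$. The region where $\eta\ne1$ contributes at most $CLR^{-1/2}\le C\varepsilon^2$ to the norm. From (7.2) we obtain
$$
\int_{B_R}\big|v(-\lambda^2,\lambda\Psi^{-1}x)-v_*(s',x)\big|^2\varpi(x)\,dx\le(1+C\varepsilon)\big(\tfrac\varepsilon2+C\varepsilon^2\big)^2\le\varepsilon^2 .
$$
Define $x'$, $\ell$ and $\mathsf O$ by $\lambda\Psi^{-1}x=x'+\ell\,\mathsf Ox$. Since $\lambda\le10^{-4}$, the new cylinder lies inside the old one. The bounds on $v$, $\mathsf E$ and $r$ are inherited. ∎

**Proposition 7.3 (Stable blow-up).** *There is $\varepsilon>0$ such that every admissible solution has a singular point in $(s,1)\times B_1$.*

*Proof.* Iterate Lemma 7.2. In the original variables we obtain times $t_k$, centres $x_k$ and scales $\ell_k$, where $\ell_0=1$ and
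$$
\ell_{k+1}\le2\lambda\ell_k,\qquad0<t_{k+1}-t_k\le2\ell_k^2,\qquad|x_{k+1}-x_k|\le C\varepsilon\ell_k .
$$
Since $t_1=-\lambda^2$, the points $(t_k,x_k)$ converge to some $(T,x_*)\in(s,1)\times B_1$, and $|x_*-x_k|\le\ell_k$.

After rescaling and rotation, the restriction of $v(t_k)$ to $B_{\ell_k}(x_k)$ lies within $C\varepsilon^{1/2}$ of $v_*|_{t=-1}$ in $L_2(B_1)$. The latter function is not constant. For small $\varepsilon$, the mean oscillation of $v(t_k)$ on $B_{2\ell_k}(x_*)$ is therefore bounded from below. ∎

## 8. Generic blow-up in finite time

### 8.1. Statement and proof of the blow-up result

**Theorem 8.1 (Stable and generic blow-up).** *Let $n\ge1$ and $\delta\in(0,1)$. There are $N\in\mathbb N$ and a non-empty set $\mathcal F$ of friction coefficients, open in the supremum norm, with the following properties.*

1. *Every $f\in\mathcal F$ satisfies $f_{ij}(c)\le(1+\delta)f_{kl}(c)$ for all $c\in\mathbb D$, $i\ne j$ and $k\ne l$.*
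2. *Let $\Sigma$ be as in Section 3, let $\Sigma'\subset\Sigma$ be open and non-empty, and let $C_r,T_0>0$. There is an open and dense set $\mathcal V\subset L_1(\Sigma;\mathbb D)$ such that, for every $f\in\mathcal F$, every weak solution of (3.1), (3.2) on $[0,T_0]$ with $c(0)\in\mathcal V$ has a singular point in $(0,T_0)\times\Sigma'$.*

*Proof.* Take $(A,v_*)$ from Proposition 6.2, with $\delta/4$ in place of $\delta$, and take $\varepsilon$ from Proposition 7.3. Let $N=m+1$.

*Step 1: the coefficients.* Since $N$ is a power of two, there are Walsh functions $\chi_1,\dots,\chi_m:\{1,\dots,N\}\to\{\pm1\}$. They have mean zero and are orthonormal for the uniform probability measure. For a small $\kappa>0$, define coordinates $v$ on $\mathbb D$ and reference coefficients by
$$
c_i=\frac1N\Big(1+\kappa\sum_kv_k\chi_k(i)\Big),\qquad f^0_{ij}(c)=\varphi(v)\Big(1-\sum_{k,l}Y_{kl}(v)\chi_k(i)\chi_l(j)\Big).
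$$
Then $f^0_{ij}=f^0_{ji}$ and $|f^0_{ij}/\varphi-1|\le\delta/4$. Let $\mathcal F$ be the open ball of radius $\kappa$ around $f^0$. For small $\kappa$, its elements are positive and satisfy assertion 1.

Write the flux relation in (3.1) as $-\nabla c=\mathsf B_f(c)J$ on the space $\{\sum_iJ_i=0\}$. If the factors $c_i,c_j$ in this relation are replaced by $1/N$, then $\mathsf B_{f^0}$ maps $\chi_l$ to
$$
\frac1N\sum_jf^0_{ij}\big(\chi_l(i)-\chi_l(j)\big)=\varphi\Big(\chi_l(i)+\sum_kY_{kl}\chi_k(i)\Big).
$$
So its matrix in the Walsh basis is $A(v)^{-1}$. On the compact set where $(\varphi,Y)\ne(1,0)$, this replacement causes an error $O(\kappa)$. Outside that set, $f^0_{ij}=1$ and $\mathsf B_{f^0}=I=A^{-1}$ exactly. Hence
$$
\mathsf B_f(c)^{-1}=A(v)+O(\kappa)\quad\text{uniformly in }c\in\mathbb D,\ f\in\mathcal F .
$$
Fix $\kappa$ so that this error is at most $\varepsilon^2/2$ and the range of $v_*$ corresponds to points of $\mathbb D$. Let $L\ge1$ bound $|v|$ on $\mathbb D$, and let $R=L^2\varepsilon^{-4}$.

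*Step 2: rescaling.* Choose coordinates centred at a point of $\Sigma'$ such that the metric is Euclidean at the origin and has determinant $1$. They are obtained from normal coordinates by replacing $x_1$ with $\int_0^{x_1}\sqrt{\det g}\,dx_1$.

For a weak solution $c$, consider $\hat v(t,x)=v(\ell^2(t+1),\ell x)$ on $[-1,1]\times B_R$. There is $\ell_0>0$, independent of $f$ and $c$, such that the following holds for $\ell<\ell_0$. The corresponding cylinder lies in $[0,T_0)\times\Sigma'$, and $\hat v$ solves (7.1) with
$$
|\mathsf E|\le\varepsilon^2,\qquad|r|\le R^{-1}(1+|\nabla\hat v|).
$$

*Step 3: the data.* Let $\mathcal V$ be the set of those $c^0$ whose coordinates $v^0$ satisfy
$$
\int_{B_R}|v^0(\ell x)-v_*(-1,x)|^2\varpi(x)\,dx<\varepsilon^2\quad\text{for some }\ell<\ell_0 .
$$
This set is open, because the topologies of $L_1$ and $L_2$ agree on $\mathbb D$-valued functions. It is dense, because any datum can be replaced by the rescaled profile on the arbitrarily small ball $B_{R\ell}$. If $c(0)\in\mathcal V$, then $\hat v$ is admissible, and Proposition 7.3 provides the singular point. ∎

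**Corollary 8.2 (Heterogeneous catalysis).** *Consider the coupled system (3.1), (3.3) on a reactor $\Omega\subset\mathbb R^{n+1}$, with $f\in\mathcal F$ and arbitrary continuous reaction rates. For all $L_0,T_0>0$ there is an open and dense set $\mathcal V\subset L_1(\partial\Omega;\mathbb D)$ with the following property. Every weak solution on $[0,T_0]$ with $c(0)\in\mathcal V$ and $0\le c_i^\Omega(0)\le L_0$ has a singular point in $(0,T_0)\times\partial\Omega$.*

*Proof.* Choose $0\le\psi\in C^2(\overline\Omega)$ with $d_i\partial_\nu\psi\ge k_i^{\rm de}$ for all $i$, and put $L_1=L_0+\|\psi\|_\infty+2$. Let $C\ge1$ bound $|r_i^\Omega|+d_i|\Delta\psi|+|\mathbf u\cdot\nabla\psi|$ for concentrations in $[0,L_1]$.

By (3.3), $d_i\partial_\nu c_i^\Omega\le k_i^{\rm de}$. The comparison principle gives $c_i^\Omega\le L_0+\psi+Ct$ as long as all bulk concentrations are at most $L_1$. Since $c^\Omega$ is bounded, the same comparison prevents its supremum from jumping upwards. Hence $c_i^\Omega\le L_1$ for $t\le1/C$.

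On this time interval the surface sources are bounded by a constant which does not depend on the solution. Apply Theorem 8.1 with $\min\{T_0,1/C\}$ in place of $T_0$. ∎

**Remark 8.3.**

1. By Weierstrass' theorem, $\mathcal F$ contains polynomial friction coefficients, and also coefficients whose diffusivities $1/f_{ij}$ are polynomials.
2. Smooth, strictly positive data are dense in $L_1(\Sigma;\mathbb D)$, so $\mathcal V$ contains such data. A classical solution starting from them cannot exist up to time $T_0$.
3. By Baire's theorem, there is a residual set of data for which the singular points of every weak solution accumulate at every point of $\{0\}\times\Sigma$.
4. The theorem fails for $\delta=0$. In that case each $c_i$ solves a scalar equation with bounded measurable diffusivity, and it is Hölder continuous for $t>0$ by the De Giorgi–Nash theorem [14].
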